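# Multi-parameter trace inequalities for all exponents, via entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the $L^p\to L^q(\mu)$ trace inequality for multi-parameter potentials, for an arbitrary measure $\mu$, any number of parameters, and all $1<p<\infty$, $0<q<\infty$. For $p\le q$ it suffices to test on single rectangles. For $q<p$ the criterion is the integrability of one Wolff potential. We also prove the capacitary strong type inequality and a substitute for the maximum principle. The results apply to products of trees, to product Riesz and Bessel potentials, and to analytic Besov spaces on the polydisc. They settle the Carleson embedding problem for $p\ne2$, which was open already on the bi-tree. The main tool is a new inequality for Shannon entropy.

## 1. Introduction

Three theorems describe trace inequalities for one-parameter potentials:

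- the capacitary strong type inequality of Maz'ya, Adams, Dahlberg and Hansson (see [AH]);
- the testing theorem of Kerman and Sawyer [KS], for $p\le q$;
- the Wolff potential criterion of Cascante, Ortega and Verbitsky [COV1, COV2], for $q<p$. Tanaka [Ta] extended it, with two potentials, to all positive dyadic operators when $1<q<p$.

Their proofs use the maximum principle, stopping times, or the maximal function of an arbitrary measure. These tools fail when cubes are replaced by rectangles. We show that the three theorems nevertheless remain true for multi-parameter potentials.

### The main theorem

Throughout,
$$1<p<\infty,\qquad s=p'=\frac p{p-1},\qquad t=s-1=\frac sp .$$

For $j=1,\dots,n$, let $\mathcal D_j$ be a countable family of nonempty measurable subsets of a space $\Omega_j$, any two of which are nested or disjoint. Let $\mathcal R$ be the family of rectangles $Q_1\times\dots\times Q_n$ with $Q_j\in\mathcal D_j$. If $R,R'\in\mathcal R$ intersect, let $R\wedge R'$ and $R\vee R'$ be the products of their smaller and of their larger sides.

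Let $w:\mathcal R\to[0,\infty)$ satisfy, for some $\kappa\ge1$,
$$w(R)\,w(R')\le\kappa\, w(R\wedge R')\,w(R\vee R')\qquad\text{whenever }R\cap R'\neq\emptyset. \tag{1}$$
This is the *corner condition* of [PP]. Every product weight $w(R)=\prod_j w_j(Q_j)$ satisfies it with $\kappa=1$.

For $f:\mathcal R\to[0,\infty)$ put
$$Tf=\sum_R w(R)f(R)1_R,\qquad \|f\|^p=\sum_Rw(R)f(R)^p,$$
$$\operatorname{Cap}E=\inf\{\|f\|^p: Tf\ge1\text{ on }E\}.$$
Let $\mu$ be any measure on $\prod_j\Omega_j$ that is finite on rectangles. Let $\mathcal N$ be the best constant in
$$\|Tf\|_{L^q(\mu)}\le\mathcal N\|f\|.$$
The Wolff potential of $\mu$, at a point and at a rectangle, is
$$V(x)=\sum_{R\ni x}w(R)\mu(R)^t,\qquad V(R)=\sum_{R'\supset R}w(R')\mu(R')^t .$$

**Theorem 1.** *Assume (1). The following hold with constants depending only on $n$, $\kappa$ and the exponents.*

**(A)** *If $p\le q<\infty$, then*
$$\mathcal N\approx\mathcal B:=\sup_{\mu(R)>0}\mu(R)^{-1/q'}\Big(\sum_{R'\subset R}w(R')\mu(R')^{s}\Big)^{1/s}.$$

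**(B)** *If $0<q<p$ and $\beta=\frac{q(p-1)}{p-q}$, then $\mathcal N^{s}\approx\|V\|_{L^\beta(\mu)}$.*

**(C)** *For every $f\geq 0$,*
$$\int_0^\infty\operatorname{Cap}\{Tf>\lambda\}\,\lambda^{p-1}\,d\lambda\lesssim\|f\|^p.$$

**(D)** *If $V<\infty$ $\mu$-a.e., then for every $\beta>0$ and $\lambda>0$,*
$$\Sigma_\beta:=\sum_{w(R)\mu(R)>0}w(R)\mu(R)^sV(R)^{\beta-1}\approx\int V^\beta d\mu,$$
$$\operatorname{Cap}\{V>\lambda\}\lesssim\lambda^{1-p-\beta}\int V^\beta d\mu .$$

Write $\mathcal E(\mu)=\sum_Rw(R)\mu(R)^s=\int V\,d\mu$, and let $|\mu|$ be the total mass. Part (D) and Hölder's inequality give the *surrogate maximum principle*
$$\sum_{V(R)\le\delta}w(R)\mu(R)^s\le C_\beta\,(\delta|\mu|)^{1-\beta}\mathcal E(\mu)^\beta,\qquad0<\beta<1. \tag{2}$$

### Previous results and what is new

For $n\ge2$ and arbitrary $\mu$, the diagonal theory has been confined to $p=2$.

- Arcozzi, Mozolyako, Perfekt and Sarfatti [AMPS] proved (C) for $p=2$, $n=2$, $w\equiv1$.
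- Part (A) for $p=q=2$ and product weights was proved for $n=2$ in [AMPVZ] and for $n=3$ in [MPVZ1].
- The best previous result is due to Paparizos and Psaromiligkos [PP]. They prove (A) for $p=q=2$ and every $n$ under (1), with the sharp constant for product weights, and they deduce a capacitary characterization. Their proof is a Hilbert space argument with traces of matrix powers.
- For $p=2$, inequality (2) was known for $n=2$ [MPVZ2], and for $n=3$ with $\beta=2/3$. Mozolyako and Volberg [MV] note that no such estimate was known for $n=4$.

The case $p=q\ne2$ is posed as open, even for $n=2$, in [MPV2]. That paper gives counterexamples to the natural extensions of the $L^2$ proofs. For $p<q$, rectangle criteria are known under additional hypotheses; see for example [TY].

To our knowledge, the following are new for every $n\geq2$:

- part (A) for $p=q\neq2$;
- parts (C) and (D) for $p\ne2$;
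- part (B), even for $p=2$, apart from the case $q=1$, which is duality.

Inequality (2) for all $\beta\in(0,1)$ also appears to be new for $p=2$, $n\ge3$.

Some hypothesis on $w$ is needed, since (A) fails for general weights [MPV1]. Inequality (2) fails at $\beta=0$ [MV]. We do not obtain sharp constants.

### Applications

On $\mathbb R^{d_j}$ let $k_j$ be one of the following kernels:

- the Riesz kernel $|x|^{\alpha_j-d_j}$ with $0<\alpha_jp<d_j$, in which case put $\rho_j=\infty$;
- the Bessel kernel of order $\alpha_j$ with $0<\alpha_jp\le d_j$, in which case put $\rho_j=1$.

Let $k=k_1\otimes\dots\otimes k_n$. For Bessel kernels, $k*L^p$ is the Sobolev space of dominating mixed smoothness. For a Radon measure $\mu$ define
$$\mathcal W\mu(x)=\int_0^{\rho_1}\!\!\cdots\!\int_0^{\rho_n}\left(\frac{\mu\big(\prod_jB(x_j,r_j)\big)}{\prod_jr_j^{\,d_j-\alpha_jp}}\right)^{t}\frac{dr_n}{r_n}\cdots\frac{dr_1}{r_1}.$$

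**Theorem 2.** *The best constant in $\|k*f\|_{L^q(\mu)}\le C\|f\|_{L^p}$ is comparable to*
$$\sup_R\ \mu(R)^{-1/q'}\|k*(1_R\mu)\|_{L^{s}(R)}\quad\text{if }p\le q<\infty,$$
*where $R$ runs over products of cubes with $\mu(R)>0$. It is comparable to $\|\mathcal W\mu\|_{L^\beta(\mu)}^{1/s}$ if $0<q<p$, with $\beta$ as in (B). Moreover, with $\operatorname{Cap}_kE=\inf\{\|f\|_p^p:f\ge0,\ k*f\ge1\text{ on }E\}$,*
$$\int_0^\infty\operatorname{Cap}_k\{k*f>\lambda\}\,\lambda^{p-1}d\lambda\lesssim\|f\|_p^p\qquad(f\geq0).$$

The analytic Besov space $B_p(\mathbb D^n)$ consists of the holomorphic functions $F$ with
$$\|F\|_{B_p}^p=\int_{\mathbb D^n}|\partial_1\cdots\partial_n(z_1\cdots z_nF)|^p\prod_j(1-|z_j|)^{p-2}\,dA(z)<\infty .$$
For $p=2$ it is the Dirichlet space. For a dyadic interval $I\subset[0,1)$ let
$$S(I)=\{re^{2\pi i\theta}:\theta\in I,\ 1-|I|\le r<1\}.$$

**Theorem 3.** *Let $\mathcal R$ consist of the boxes $\prod_jS(I_j)$, and let $w\equiv1$. For every finite measure $\mu$ on $\mathbb D^n$ and $0<q<\infty$, the norm of the embedding $B_p(\mathbb D^n)\to L^q(\mu)$ is comparable to $\mathcal N$. It is therefore given by (A) or (B). In particular, $B_p(\mathbb D^n)$ embeds in $L^p(\mu)$ if and only if*
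$$\sum_{R'\subset R}\mu(R')^{p'}\le C\mu(R)\qquad\text{for every box }R.$$

This was known for $n=1$ (see [ARS] for $q=p$), and for $p=q=2$ by the works cited above.

### Method

We express norms through entropy, as in the entropic form of the Brascamp–Lieb inequalities [CC]. We use (1) in the spirit of the FKG inequality [FKG], by passing from two random rectangles to their meet and join. The new ingredient is Theorem 4, which is proved by induction on the number of parameters.

## 2. An entropy inequality

A *forest* is a finite partially ordered set in which the elements above any given element form a chain. Let $\mathcal T=\mathcal T_1\times\dots\times\mathcal T_n$ be a product of forests, ordered coordinatewise. For $n=0$ it is a single point.

If $a,b\in\mathcal T$ have a common lower bound, then their coordinatewise minimum $a\wedge b$ and maximum $a\vee b$ are defined. We assume that $w:\mathcal T\to[0,\infty)$ satisfies (1) for all such pairs.

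All random variables take finitely many values, and we enlarge the probability space freely. We write $H$ for Shannon entropy and $I$ for mutual information, with natural logarithms.

For random elements $X\le A$ of $\mathcal T$ define
$$\begin{aligned}\Phi(X,A)&=\mathbb E\log w(A)+H(A)-sI(X;A)\\&=\mathbb E\log w(A)+H(A|X)-tI(X;A),\end{aligned}$$
and
$$\Psi(X)=\max_{A\ge X}\Phi(X,A).$$
The maximum is over all joint laws with the given law of $X$. It is attained, by compactness and upper semicontinuity.

**Theorem 4.** *For each $\varepsilon\in(0,1]$ there is $C=C(n,p,\kappa,\varepsilon)$ such that*
$$\Phi(X,A)\le(1-\varepsilon)\Psi(A)+\varepsilon\Psi(X)+C$$
*whenever $X\le A$ and $w(A)>0$ almost surely.*

By Lemma 7(a) below, $\Psi(X)$ measures how large a normalized potential can be at $X$. Thus, if $A$ is a nearly optimal ancestor of $X$, some potential is already almost that large at $A$. This is our substitute for the maximum principle.

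### 2.1. Basic properties

For a random variable $\Pi$, let $\Phi(X,A|\Pi)$ and $\Psi(X|\Pi)$ be the averages over $\pi$ of $\Phi$ and $\Psi$ computed conditionally on $\Pi=\pi$.

If the coordinates are split into two groups, we write $\mathcal T=\mathcal T'\times\mathcal T''$ and $y=(y',y'')$. Each slice $w(u,\cdot)$ satisfies (1) on $\mathcal T''$. For a random $U\in\mathcal T'$ and random $Y''\le Z$ in $\mathcal T''$, put
$$\Phi_U(Y'',Z)=\mathbb E\log w(U,Z)+H(Z|U)-sI(Y'';Z|U),$$
$$\Psi_U(Y'')=\max_{Z\geq Y''}\Phi_U(Y'',Z).$$
These are the averages over $u$ of $\Phi$ and $\Psi$ for the weight $w(u,\cdot)$, computed conditionally on $U=u$.

**Lemma 5.**

(a) *If $X\le Y$, then $\Psi(Y)\le\Psi(X)$.*

(b) *We have $\Phi(X,A|\Pi)=\Phi(X,A)+tI(A;\Pi)-sI(A;\Pi|X)$. Consequently*
$$\Psi(X)\le\Psi(X|\Pi)\le\Psi(X)+tH(\Pi).$$

(c) *If $Y'\le U$, then $\Psi_U(Y'')\le\Psi(Y)-H(U)+sI(Y;U)$.*

*Proof.* (a) Take $A$ optimal for $Y$ and conditionally independent of $X$ given $Y$. Then $I(X;A)\le I(Y;A)$, so $\Phi(X,A)\ge\Phi(Y,A)$.

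(b) The identity follows from $\Phi(X,A)=\mathbb E\log w(A)-tH(A)+sH(A|X)$. For the first inequality, take $A$ optimal for $X$ and conditionally independent of $\Pi$ given $X$. For the second, take $A$ optimal on each event $\Pi=\pi$.

(c) Take $Z$ optimal for $\Psi_U(Y'')$ and conditionally independent of $Y$ given $(U,Y'')$. Then $Y\le(U,Z)$ and
$$I(Y;U,Z)=I(Y;U)+I(Y'';Z|U).$$
Hence $\Psi(Y)\geq\Phi(Y,(U,Z))=\Psi_U(Y'')+H(U)-sI(Y;U)$. ∎

If $X\le A$ and $w(A)>0$, then
$$\log\min_{w(a)>0}w(a)-t\log|\mathcal T|\le\Phi(A,A)\le\Psi(A)\le\Psi(X)\le\log\sum_aw(a). \tag{3}$$
In particular, all terms in Theorem 4 are finite.

For $n=0$ the theorem is trivial. For the rest of this section let $n\geq1$, and assume the theorem for fewer than $n$ factors.

### 2.2. Two rectangles

**Lemma 6.** *Let $0<\varepsilon\le1/s$. Let $X\le P$ and $X\le A$, with $w(P)w(A)>0$. Suppose that, for a fixed splitting whose first group is nonempty, $A'\le P'$ and $P''\le A''$ almost surely. Then*
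$$\begin{aligned}\Phi(X,P)+\Phi(X,A)-\Phi(X,P\wedge A)\le{}&(1-\varepsilon)\Psi(A)+\varepsilon\Psi(X)\\&+(s+1)I(P;A|X)+C_0,\end{aligned}$$
*where $C_0=C_0(n,p,\kappa,\varepsilon)\geq0$.*

*Proof.* Put $U=P'$, $J=P\wedge A=(A',P'')$ and $\iota=I(P;A|X)$. Then $P\vee A=(U,A'')$. By (1), $w$ is positive at both $J$ and $(U,A'')$. Denote the left side of the claim by $\Delta$.

We have
$$H(P|X)+H(A|X)=H(P,A|X)+\iota,$$
$$I(X;P)+I(X;A)=I(X;P,A)+I(P;A)-\iota.$$
Since $I(X;J)\le I(X;P,A)$, condition (1) gives
$$\Delta\le\log\kappa+s\iota+\mathbb E\log w(U,A'')+H(P,A|X)-H(J|X)-tI(P;A).$$
By the chain rule,
$$H(P,A|X)-H(J|X)=H(U,A''|J,X)\le H(U|X)+H(A''|U,P''),$$
$$I(P;A)\ge I(U;A)+I(P'';A''|U).$$
Therefore
$$\Delta\le\log\kappa+s\iota+\Phi_U(P'',A'')+H(U|X)-tI(A;U). \tag{4}$$

The product $\mathcal T''$ has fewer than $n$ factors. Apply the induction hypothesis to $P''\le A''$ on each event $U=u$. Then apply Lemma 5(a) to $X''\le P''$, and Lemma 5(c) with $Y=A$ and with $Y=X$:
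$$\begin{aligned}\Phi_U(P'',A'')&\le(1-\varepsilon)\Psi_U(A'')+\varepsilon\Psi_U(X'')+C\\&\le(1-\varepsilon)\Psi(A)+\varepsilon\Psi(X)-H(U)\\&\qquad+s(1-\varepsilon)I(A;U)+s\varepsilon I(X;U)+C.\end{aligned}$$
Insert this in (4). Since $s-t=1$, the terms involving $U$ add up to
$$(1-s\varepsilon)\big(I(A;U)-I(X;U)\big).$$
This is at most $\iota$, because $0\le1-s\varepsilon\le1$ and
$$I(A;U)\le I(X;U)+I(A;U|X)\le I(X;U)+\iota.\qquad∎$$

### 2.3. Proof of Theorem 4

Given $X$, define the nonnegative deficits
$$\varphi(A)=\Psi(X)-\Phi(X,A),\qquad\psi(A)=\Psi(X)-\Psi(A).$$
Fix $\mathcal T$ and $w$. For $L\geq0$, let $M(L)$ be the least nonnegative number such that
$$\psi(A)\le L\varphi(A)+M(L)$$
for all $X\le A$ with $w(A)>0$. The function $M$ is nonincreasing, and $M(0)<\infty$ by (3).

It suffices to bound $M(L)$, for each $L>1$, in terms of $n,p,\kappa,L$ only. This gives the theorem with $\varepsilon=1-1/L$, and the case $\varepsilon=1$ is trivial.

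Fix $L_0\in(1,p]$. Lemma 6 with $\varepsilon=1-1/L_0\le1/s$ reads
$$\psi(A)\le L_0\big[\varphi(A)+\varphi(P)-\varphi(P\wedge A)+(s+1)I(P;A|X)+C_0\big]. \tag{5}$$
We claim that, for $L_0\le L\le2L_0$ and every integer $N\ge1$,
$$M(L+L_0/N)\le\tfrac12M(L)+C_1N^2,\qquad C_1=C_1(n,p,\kappa,L_0). \tag{6}$$

Let $X\le A$ with $w(A)>0$. Let $A^1,\dots,A^{2N}$ be conditionally independent copies of $A$ given $X$. Let $\Pi$ record which of the relations $A^k_j\le A^l_j$ hold. Then $h:=H(\Pi)\le4nN^2$.

**Work conditionally on $\Pi=\pi$.** All entropies and deficits in this step refer to the conditional law. Relabel the copies so that their first coordinates satisfy $A_1^1\ge A^2_1\ge\dots\ge A_1^{2N}$. Write $\varphi_k=\varphi(A^k)$ and $\psi_k=\psi(A^k)$, and put
$$\begin{aligned}\tau&=\sum_kH(A^k|X)-H(A^1,\dots,A^{2N}|X)\\&=\sum_kI(A^1,\dots,A^{k-1};A^k|X).\end{aligned}$$

Choose $m\le N$ with $\varphi_m\le N^{-1}\sum_k\varphi_k$. For $k\ge m$ let $P^k=A^m\wedge\dots\wedge A^k$. By (1), $w(P^k)>0$.

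For $k>m$, the set of coordinates $j$ with $A_j^k\le P_j^{k-1}$ is determined by $\pi$ and contains $j=1$. So (5) applies with $P=P^{k-1}$ and $A=A^k$. Summing over $k$, the terms $\varphi(P^{k-1})-\varphi(P^k)$ telescope, and we obtain
$$\sum_{k>m}\psi_k\le L_0\Big[\sum_{k>m}\varphi_k+\varphi_m+(s+1)\tau+2NC_0\Big].$$
For $k\le m$ use $\psi_k\le L\varphi_k+M(L)$. Altogether,
$$\sum_k\psi_k\le\Big(L+\frac{L_0}N\Big)\sum_k\varphi_k+NM(L)+L_0(s+1)\tau+2NL_0C_0. \tag{7}$$

**Average over $\pi$.** Inequality (7) is symmetric in the copies, so we may return to the original labels. By Lemma 5(b), the average of $\psi_k$ is at least $\psi(A)-th$, and the average of $\varphi_k$ is at most $\varphi(A)+(s+t)h$. The average of $\tau$ is
$$\sum_kH(A^k|X,\Pi)-H(A^1,\dots,A^{2N}|X,\Pi).$$
By conditional independence, this is at most $2NH(A|X)-\big(2NH(A|X)-h\big)=h$. Dividing the averaged inequality by $2N$ proves (6).

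**Iterate.** Let $0<\eta\le1$, and for $i\geq1$ put
$$N_i=\lceil2i^2/\eta\rceil,\qquad L_i=L_0\Big(1+\sum_{k\ge i}N_k^{-1}\Big)\le(1+\eta)L_0.$$
By (6), $M(L_i)\le\frac12M(L_{i+1})+C_1N_i^2$. Since $M(L_i)\le M(0)<\infty$, it follows that
$$M\big((1+\eta)L_0\big)\le M(L_1)\le C_1\sum_{i\ge1}2^{1-i}N_i^2.$$
The right side depends only on $n,p,\kappa,L_0,\eta$, and $(1+\eta)L_0$ can be arbitrarily close to $1$. ∎

## 3. Proof of Theorem 1

### 3.1. Reduction to finite families

Two of the inequalities are immediate. Testing the dual trace inequality on $1_R$ gives $\mathcal B\le\mathcal N$. Also,
$$\int V^\beta d\mu=\sum_{w(R)\mu(R)>0}w(R)\mu(R)^t\int_RV^{\beta-1}d\mu,$$
and $V\ge V(R)$ on $R$. Hence $\Sigma_\beta\ge\int V^\beta d\mu$ for $\beta\le1$, and $\Sigma_\beta\le\int V^\beta d\mu$ for $\beta\ge1$.

For the remaining inequalities, choose finite subfamilies $\mathcal T_j\subset\mathcal D_j$, ordered by inclusion. Move each point of $\bigcup_{R\in\mathcal T}R$ to the smallest member of $\mathcal T$ containing it, and discard the other points. This turns $\mu$ into a measure on $\mathcal T$. The measure of a rectangle $a$ becomes $\mu[a]:=\mu\{x\in\mathcal T:x\le a\}$, and
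$$Tf(x)=\sum_{a\ge x}w(a)f(a),\qquad V(x)=\sum_{a\ge x}w(a)\mu[a]^t.$$

As the $\mathcal T_j$ increase to $\mathcal D_j$, the truncated $\mathcal N$, $V$ and $Tf$ increase to the original ones. The truncated $\mathcal B$ is at most the original. Truncation increases $V(R)^{\beta-1}$ for $\beta<1$ and decreases it for $\beta>1$. So (A), (B) and the estimates for $\Sigma_\beta$ pass to the limit.

The capacity estimates pass to the limit too, because $\operatorname{Cap}\bigcup_m E_m=\lim_m\operatorname{Cap}E_m$ for increasing sets. We recall the standard argument. If the limit is finite, take nearly optimal admissible functions for $E_m$. By Mazur's lemma we may replace them by admissible $g_m$ with $\sum_m\|g_{m+1}-g_m\|$ arbitrarily small. Then $\sup_mg_m$ is admissible for the union.

From now on we work on $\mathcal T$. In (A), (B) and (D) we assume $\mathcal E(\mu)>0$, since otherwise there is nothing to prove.

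### 3.2. Variational formulas

We use the Gibbs principle, also in conditional form: for $c\geq0$,
$$\mathbb E\log c(A)+H(A)\le\log\sum_ac(a), \tag{G}$$
with equality when the law of $A$ is proportional to $c$. Put
$$D(X)=-H(X)-\mathbb E\log\mu\{X\}.$$
Then (G) gives
$$\log\int F\,d\mu=\max_X\big(\mathbb E\log F(X)-D(X)\big). \tag{8}$$

Suppose that $\mu[A]>0$. A *resampling below $A$* is a variable $\tilde X\le A$ whose law given $A=a$ is $\mu$ restricted to $\{x\le a\}$ and normalized.

**Lemma 7.**

(a) *$\Psi(X)=s\max_{\|f\|\le1}\mathbb E\log Tf(X)$.*

(b) *$s\log\mathcal N=\max_X\big(\Psi(X)-\frac sqD(X)\big)$.*

(c) *If $X\le A$ and $D(X)<\infty$, then $-\mathbb E\log\mu[A]\le D(X)+I(X;A)$. Equality holds if $X$ is a resampling below $A$.*

(d) *If $X\le Y$ and $D(X)<\infty$, then $\Psi(Y)\le\mathbb E\log V(Y)+tD(X)$.*

(e) *Let $E\ne\emptyset$ have finite capacity. There is a probability measure $\nu_E$ on $E$ such that $\nu_E(F)^p\le\operatorname{Cap}F/\operatorname{Cap}E$ for all $F$, and $\Psi(X)\le-t\log\operatorname{Cap}E$ when $X$ has law $\nu_E$.*

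*Proof.* (a) By (G), applied conditionally on $X$,
$$\mathbb E\log Tf(X)=\max_{A\ge X}\big(\mathbb E\log(wf)(A)+H(A|X)\big).$$
For fixed $A$ with $w(A)>0$, (G) with $c=wf^p$ gives
$$\max_{\|f\|\le1}\mathbb E\log f(A)=-\tfrac1p\big(\mathbb E\log w(A)+H(A)\big).$$
Interchanging the two maxima yields $\max_A\Phi(X,A)/s$.

(b) Combine (a) with (8) for $F=(Tf)^q$.

(c) This is (G), applied conditionally on $A=a$ with $c(x)=\mu\{x\}1_{x\le a}$.

(d) Take $A$ optimal for $Y$ and conditionally independent of $X$ given $Y$. By (c),
$$I(Y;A)\ge I(X;A)\ge-\mathbb E\log\mu[A]-D(X).$$
Hence $\Psi(Y)\le\mathbb E\log\big(w(A)\mu[A]^t\big)+H(A|Y)+tD(X)$. Now apply (G) conditionally on $Y$.

(e) We have $(\operatorname{Cap}E)^{-1/p}=\max_{\|f\|\le1}\min_ETf$. By the minimax theorem there is a probability measure $\nu_E$ on $E$ with
$$\int Tf\,d\nu_E\le(\operatorname{Cap}E)^{-1/p}\|f\|\qquad\text{for all }f\geq0.$$
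The first claim follows by taking $f$ admissible for $F$. The second follows from (a) and Jensen's inequality. ∎

### 3.3. Proof of (A)

Multiply $w$ by a constant so that $\mathcal N=1$. By Lemma 7(b), $\Psi(Y)\le\frac sqD(Y)$ for all $Y$, with equality for some $X$. Write $D=D(X)$.

Choose $X\le A\le B$ with $\Phi(X,A)=\Psi(X)$ and $\Phi(A,B)=\Psi(A)$. Theorem 4 with $\varepsilon=1/2$, applied to each of these two pairs, gives
$$\Phi(A,B)=\Psi(A)\ge\tfrac sqD-C,\qquad\Psi(B)\ge\tfrac sqD-C.$$

Let $\tilde X$ be a resampling below $B$, and put $\tilde D=D(\tilde X)$. Since $\frac sq\tilde D\ge\Psi(\tilde X)\ge\Psi(B)$, we have $\tilde D\ge D-C$. Also,
$$s\big(I(\tilde X;B)-I(A;B)\big)=\Phi(A,B)-\Phi(\tilde X,B)\ge\tfrac sq(D-\tilde D)-C.$$
By Lemma 7(c),
$$\begin{aligned}-\mathbb E\log\mu[B]&=\tilde D+I(\tilde X;B)\\&\ge D+I(A;B)+\tfrac1{q'}(\tilde D-D)-C\\&\ge D+I(A;B)-C.\end{aligned}$$

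Apply (G) conditionally on $B$, and use the definition of $\mathcal B$:
$$\begin{aligned}\mathbb E\log\big(w(A)\mu[A]^s\big)+H(A|B)&\le s\log\mathcal B+\tfrac s{q'}\mathbb E\log\mu[B]\\&\le s\log\mathcal B-\tfrac s{q'}\big(D+I(A;B)\big)+C.\end{aligned}$$
By Lemma 7(c), the left side is at least
$$\Phi(X,A)-sD-I(A;B)=-\tfrac s{q'}D-I(A;B).$$
Since $q\ge p$, we have $s\ge q'$. Therefore
$$s\log\mathcal B\ge\big(\tfrac s{q'}-1\big)I(A;B)-C\ge-C.\qquad∎$$

### 3.4. Proof of (B) and (D)

The exponents $q\in(0,p)$ and $\beta\in(0,\infty)$ determine each other by $s/q=t+1/\beta$. We have $\beta\ge1$ exactly when $q\ge1$. Also $p\beta/q=p-1+\beta$.

Replacing $w$ by $cw$ multiplies $V$ and $\mathcal N^s$ by $c$, and capacity by $c^{1-p}$. So we may assume $\int V^\beta d\mu=1$. By Lemma 7(d) and (8),
$$\Psi(X)\le\mathbb E\log V(X)+tD(X)\le\tfrac sqD(X). \tag{9}$$
Thus $\mathcal N\le1$. It remains to prove that $\mathcal N\gtrsim1$, that $\Sigma_\beta\approx1$, and the capacity bound.

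Below, $\tilde X$ is a resampling below $A$ and $\tilde D=D(\tilde X)$. By (G) and Lemma 7(c),
$$\log\Sigma_\beta=\max_A\big(\Phi(\tilde X,A)-s\tilde D+(\beta-1)\mathbb E\log V(A)\big), \tag{10}$$
where the maximum is over $A$ with $w(A)\mu[A]>0$.

**The case $\beta<1$.** Theorem 4 with $\varepsilon=\beta$ and Lemma 7(d) give
$$\Phi(\tilde X,A)\le(1-\beta)\mathbb E\log V(A)+\beta\,\mathbb E\log V(\tilde X)+t\tilde D+C.$$
So the expression in (10) is at most $\beta\,\mathbb E\log V(\tilde X)-\tilde D+C$. By (8) this is at most $C$. Hence $\Sigma_\beta\lesssim1$.

Put $f(a)=\mu[a]^tV(a)^{(\beta-1)/p}$ if $w(a)\mu[a]>0$, and $f(a)=0$ otherwise. Then $\|f\|^p=\Sigma_\beta$. Since $V(a)\le V(x)$ for $a\geq x$,
$$Tf\ge V^{1+(\beta-1)/p}=V^{\beta/q}.$$
This gives both $\mathcal N\gtrsim1$ and $\operatorname{Cap}\{V>\lambda\}\lesssim\lambda^{-p\beta/q}$.

**The case $\beta\ge1$.** Let $X$ be any variable with $V(X)>0$. Given $X$, choose $A\ge X$ with probability proportional to $w(a)\mu[a]^t$. By the equality cases of (G) and Lemma 7(c),
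$$\begin{aligned}\mathbb E\log V(X)&=\mathbb E\log w(A)+t\,\mathbb E\log\mu[A]+H(A|X)\\&=\tfrac1s\Phi(X,A)+\tfrac1p\Phi(\tilde X,A)-t\tilde D.\end{aligned}$$
Apply Theorem 4 with $\varepsilon=q/\beta=\frac{p-q}{p-1}\in(0,1]$. Since $\frac{1-\varepsilon}s+\frac1p=\frac qp$, we get
$$\begin{aligned}\mathbb E\log V(X)\le\frac\varepsilon s\Psi(X)&+\frac{1-\varepsilon}s\Big[\Psi(A)-\frac sq\tilde D\Big]\\&+\frac1p\Big[\Phi(\tilde X,A)-\frac sq\tilde D\Big]+C.\end{aligned} \tag{11}$$
Each bracket is at most $\Psi(\tilde X)-\frac sq\tilde D\le s\log\mathcal N\le0$.

If $E=\{V>\lambda\}$ is nonempty, let $X$ have law $\nu_E$. Then (11) and Lemma 7(e) give $\log\lambda\le-\frac\varepsilon p\log\operatorname{Cap}E+C$. This is the capacity bound.

Next let $X$ have law $V^\beta\mu$. Then $\mathbb E\log V(X)=D(X)/\beta$, while $\frac\varepsilon s\Psi(X)\le D(X)/\beta$ by (9). So the second bracket in (11) is at least $-C$, which proves $\mathcal N\gtrsim1$.

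If $\beta>1$, then $\varepsilon<1$, and the first bracket is also at least $-C$. By Lemma 7(d),
$$\mathbb E\log V(A)\ge\Psi(A)-t\tilde D\ge\tilde D/\beta-C.$$
Now (10) gives
$$\log\Sigma_\beta\ge\Big(\frac sq-s+\frac{\beta-1}\beta\Big)\tilde D-C=-C.$$
For $\beta=1$ we have $\Sigma_1=1$. ∎

### 3.5. Proof of (C)

Let
$$S^*=\sup_{\|f\|\le1}\sum_{k\in\mathbb Z}2^{kp}\operatorname{Cap}\{Tf>2^k\}.$$
This is finite because $\mathcal T$ is finite, and we may assume it is positive. We must bound it uniformly.

Choose $f$ with $\|f\|\le1$, and finitely many $k$ with $E_k=\{Tf>2^k\}\ne\emptyset$, such that
$$S:=\sum_k2^{kp}\operatorname{Cap}E_k\ge S^*/2.$$
Let $K$ be a random integer with $\mathbb P(K=k)=2^{kp}\operatorname{Cap}E_k/S$. Given $K=k$, let $X$ have law $\nu_{E_k}$. Put $m=\mathbb E\log2^K$. By Lemma 7(a) and (e),
$$\Psi(X)\ge sm,\qquad\Psi(X|K)\le-t\,\mathbb E\log\operatorname{Cap}E_K=sm+tH(K)-t\log S.$$

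Take $A$ optimal for $X$ and conditionally independent of $K$ given $X$. Lemma 5(b) gives $\Psi(X)+tI(A;K)\le\Psi(X|K)$. Hence
$$\log S\le H(K|A). \tag{12}$$

It remains to show that $A$ nearly determines $K$. By Theorem 4, $\Psi(A)\ge\Psi(X)-C$. So Lemma 7(a) provides $v=Tg$ with $\|g\|\le1$ and $\mathbb E\log v(A)\ge m-C$. The integer variable
$$Z=\lceil\log_2v(A)\rceil-K$$
therefore satisfies $\mathbb EZ\ge-C$.

Since $v(A)\le v(X)$, Jensen's inequality and Lemma 7(e) give, for integers $j\ge0$,
$$\mathbb P(Z>j)^p\le\mathbb P\big(v(X)>2^{K+j}\big)^p\le\frac1S\sum_k2^{kp}\operatorname{Cap}\{v>2^{k+j}\}\le2^{1-jp}.$$
Thus $\mathbb EZ^+\le4$, and so $\mathbb E|Z|\le C$. By (G) with $c(z)=2^{-|z|}$,
$$H(K|A)\le H(Z)\le\log3+\mathbb E|Z|\log2\le C.$$
With (12), this bounds $S^*$. Theorem 1 is proved. ∎

## 4. Product potentials

### 4.1. Proof of Theorem 2

Let $\mathcal D_j$ be any dyadic grid in $\mathbb R^{d_j}$. In the Bessel case keep only the cubes of side $\ell(Q)\le\ell_0$, where $\ell_0$ is a fixed power of $2$ on which constants may depend. Put
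$$\gamma(R)=\prod_j\ell(Q_j)^{\alpha_j},\qquad w(R)=\gamma(R)^s|R|^{-t}.$$
With the substitution $w(R)g(R)=\gamma(R)a_R$, we have
$$Tg=\sum_R\gamma(R)a_R1_R,\qquad\|g\|^p=\sum_R|R|a_R^p.$$
The Bessel kernel is comparable to $|x|^{\alpha-d}$ on bounded sets and is $O(e^{-|x|/2})$ at infinity [AH, §1.2]. Summing geometric series gives, for both kinds of kernel,
$$\sum_{R\ni x,y}\frac{\gamma(R)}{|R|}\lesssim k(x-y). \tag{13}$$

**Lemma 8.** *For each $g\ge0$ there is $f\ge0$ with $Tg\le k*f$ everywhere and $\|f\|_p\lesssim\|g\|$. For each $0\le f\in L^p$ there is $g\ge0$ with $k*f\le Tg$ everywhere and $\|g\|\lesssim\|f\|_p$.*

*Proof.* Write $\langle f\rangle_R$ for the average of $f$ over $R$. For the first claim take $f=\sup_Ra_R1_R$. Then $\|f\|_p\le\|g\|$ and $a_R\le\langle f\rangle_R$. By (13), $Tg\lesssim k*f$, and we rescale $f$.

For the second claim, first let $n=1$. Apart from the part $|x-y|\geq\ell_0$ of the convolution in the Bessel case,
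$$k*f\lesssim\sum_Q\ell(Q)^\alpha\langle f\rangle_Q1_{3Q}.$$
Let $m_Q=\sup_{Q'\supset Q}\langle f\rangle_{Q'}$ and $b_Q=m_Q-m_{\hat Q}\ge0$. Here $\hat Q$ is the parent of $Q$, and $m_{\hat Q}=0$ if there is none. Then $\langle f\rangle_Q\le\sum_{Q'\supset Q}b_{Q'}$. By the dyadic maximal theorem,
$$\sum_Q|Q|b_Q^p\le\int\Big(\sum_Qb_Q1_Q\Big)^p\lesssim\|f\|_p^p.$$
Since $\sum_{Q\subset Q'}\ell(Q)^\alpha1_{3Q}\lesssim\ell(Q')^\alpha1_{3Q'}$, we can take $a_Q$ to be a constant times the sum of $b_{Q'}$ over the $3^d$ cubes $Q'\subset3Q$ of side $\ell(Q)$.

To cover the Bessel tail, for $\ell(Q)=\ell_0$ add to $a_Q$ a constant times
$$\sum_{\ell(Q')=\ell_0}e^{-\operatorname{dist}(Q,Q')/2}\langle f\rangle_{Q'}.$$
Young's inequality bounds these terms in $\ell^p$.

For general $n$, apply this construction in the first variable with the other variables fixed. The coefficients are nonnegative measurable functions of the other variables. Apply the construction to each of them in the second variable, and so on. ∎

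By Lemma 8, the trace constant of $k$ is comparable to $\mathcal N$, and $\operatorname{Cap}_k\approx\operatorname{Cap}$. The capacitary inequality follows from (C).

The testing constant in Theorem 2 is at most the trace constant, by duality. It is at least a multiple of $\mathcal B$, because (13) gives
$$\int_R\big(k*(1_R\mu)\big)^s\gtrsim\sum_{R'\subset R}|R'|\Big(\frac{\gamma(R')\mu(R')}{|R'|}\Big)^s=\sum_{R'\subset R}w(R')\mu(R')^s.$$
So the case $p\le q$ follows from (A).

For $q<p$, note that $V\lesssim\mathcal W\mu$ pointwise when $\ell_0$ is small. Conversely, every ball in $\mathbb R^{d_j}$ lies in a cube of comparable size from one of $3^{d_j}$ shifted dyadic grids. So $\mathcal W\mu$ is bounded by a constant times the sum of the potentials $V$ of finitely many product grids, with $\ell_0$ large. Lemma 8 and (B) apply to each of these grids, which completes the proof. ∎

### 4.2. Tensor products and positive dyadic operators

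We record a principle that is used again in Section 5. Let $A_j,B_j$ be integral operators with nonnegative kernels, and suppose that $\|A_j\nu\|_{L^s}\lesssim\|B_j\nu\|_{L^s}$ for all positive measures $\nu$. Then
$$\|(A_1\otimes\dots\otimes A_n)\nu\|_{L^s}\lesssim\|(B_1\otimes\dots\otimes B_n)\nu\|_{L^s}\qquad(\nu\ge0). \tag{14}$$
Indeed, applying positive operators in all variables but one leaves a positive measure in that variable. So Tonelli's theorem lets us replace one factor at a time.

Consider now the multi-parameter version of the operator in [Ta]:
$$T_K[f\sigma]=\sum_RK(R)\Big(\int_Rf\,d\sigma\Big)1_R,\qquad K=\bigotimes_jK_j,\quad\sigma=\bigotimes_j\sigma_j.$$
Suppose that each pair $(K_j,\sigma_j)$ satisfies the DLBO condition of [COV1]. This means that
$$\sigma_j(Q)^{-1}\sum_{Q'\subset Q}K_j(Q')\sigma_j(Q')1_{Q'}$$
is uniformly comparable on $Q$ to a finite constant $\bar K_j(Q)$.

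The equivalence [Ta, Lemma 2.1], due to [COV1], states that for $c_Q\geq0$,
$$\int\Big(\sum_Q\frac{c_Q1_Q}{\sigma_j(Q)}\Big)^sd\sigma_j\approx\sum_Qc_Q\Big(\frac1{\sigma_j(Q)}\sum_{Q'\subset Q}c_{Q'}\Big)^t.$$
Taking $c_Q=K_j(Q)\sigma_j(Q)\nu(Q)$ gives
$$\|T_{K_j}\nu\|_{L^s(\sigma_j)}^s\approx\sum_Qw_j(Q)\nu(Q)^s,\qquad w_j(Q)=K_j(Q)\sigma_j(Q)\bar K_j(Q)^t.$$
By (14) and duality, for $q\ge1$ the norm of $T_K:L^p(\sigma)\to L^q(\mu)$ is comparable to $\mathcal N$ for $w=\bigotimes_jw_j$. So (A) and (B) characterize it for every $\mu$.

## 5. Proof of Theorem 3

### 5.1. The upper bound

Let $G=\partial_1\cdots\partial_n(z_1\cdots z_nF)$. Then
$$F(z)=\int_{[0,1]^n}G(r_1z_1,\dots,r_nz_n)\,dr.$$
Let $S^+(I)=\{z\in S(I):|z|<1-|I|/2\}$. The set $\{r\in[0,1]:rz\in S^+(I)\}$ has measure at most $|I|1_{S(I)}(z)$. Hence $|F|\le Tg$, where
$$g\Big(\prod_jS(I_j)\Big)=\Big(\prod_j|I_j|\Big)\sup_{\prod_jS^+(I_j)}|G|.$$
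The sub-mean value inequality on slightly enlarged cells, which have bounded overlap, gives $\|g\|\lesssim\|F\|_{B_p}$. So the embedding norm is $\lesssim\mathcal N$.

### 5.2. Three estimates in one variable

Let $\zeta_I$ be the point of the circle corresponding to the midpoint of $I$, and put
$$\chi_I(z)=\big(1+|z-\zeta_I|/|I|\big)^{-3}.$$
Call $z$ *far from $I$* if $|z-\zeta_I|>10|I|$. On $S(I)$ we have $|z-\zeta_I|\le5|I|$.

For $g_I\geq0$ and finite positive measures $\nu$ on $\mathbb D$, we claim that
$$\int_{\mathbb D}\Big(\sum_Ig_I|I|^{-1}\chi_I\Big)^p(1-|z|)^{p-2}dA\lesssim\sum_Ig_I^p, \tag{15}$$
$$\sum_I\Big(\int\chi_I\,d\nu\Big)^s\lesssim\mathcal E(\nu), \tag{16}$$
$$\sum_I\nu(S(I))^t\int_{\text{far from }I}\chi_I\,d\nu\lesssim|\nu|^t\,\mathcal E(\nu)^{1/s}. \tag{17}$$

*Proof of (15).* Let $\delta=1-|z|$. We have $\sum_{|I|=\ell}\chi_I(z)\lesssim\min(1,\ell^2/\delta^2)$, and hence $\sum_I|I|^{-1/s}\chi_I(z)\lesssim\delta^{-1/s}$. By Hölder's inequality, the integrand in (15) is
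$$\lesssim\sum_Ig_I^p|I|^{-1-1/s}\chi_I\,\delta^{-1/p}.$$
Finally, $\int\chi_I\,\delta^{-1/p}dA\lesssim|I|^{1+1/s}$.

*Proof of (16).* For $m\geq0$, the set $\{z\in\mathbb D:|z-\zeta_I|\le2^m|I|\}$ is covered by $O(1)$ boxes $S(J)$ with $|J|=\min(2^m|I|,1)$. Each $J$ is used by $O(2^m)$ intervals $I$. By Minkowski's inequality, the $s$-th root of the left side is $\lesssim\sum_m2^{-3m}2^{m/s}\mathcal E(\nu)^{1/s}$.

*Proof of (17).* Put
$$a_I=\nu(S(I)),\qquad b_I=\int_{\text{far from }I}\chi_I\,d\nu,\qquad c_I=\int\chi_I\,d\nu.$$
If $y\in S(I)$ and $z$ is far from $I$, then $|z-\zeta_I|\approx|z-y|>5|I|$. For fixed $y\in S(J)$ and $z$, the sum of $\chi_I(z)$ over all such $I\subset J$ is therefore
$$\lesssim\min\big(1,|J|/|z-y|\big)^3\lesssim\chi_J(z).$$
Integrating in $y$ and $z$ gives $\sum_{I\subset J}a_Ib_I\lesssim a_Jc_J$.

For $m\geq0$ consider the intervals with $2^{-m-1}|\nu|<a_I\le2^{-m}|\nu|$. There are at most $2^{m+1}$ maximal ones, denoted by $J$. By Hölder's inequality and (16), this group contributes to (17) at most a constant times
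$$(2^{-m}|\nu|)^t\sum_Jc_J\lesssim2^{-mt}2^{m/p}|\nu|^t\mathcal E(\nu)^{1/s}.$$
This is summable in $m$, since $t>1/p$.

### 5.3. The lower bound

For a finite positive measure $\nu$ with compact support in $\mathbb D^n$, put
$$\|\nu\|_*=\sup\Big\{\Big|\int F\,d\nu\Big|:\|F\|_{B_p}\le1\Big\}.$$
We prove by induction on $n$ that
$$\mathcal E(\nu)^{1/s}\le C_2\|\nu\|_*. \tag{18}$$
For $n=0$ both quantities equal $|\nu|$.

Let
$$\phi_I(z)=\Big(1+\frac{1-\bar\zeta_Iz}{\Lambda|I|}\Big)^{-3}.$$
For $R=\prod_jS(I_j)$, let $\phi_R$ and $\chi_R$ be the corresponding tensor products. Fix $\Lambda=\Lambda(n)$ so large that $\operatorname{Re}\phi_R(z)\ge1/2$ whenever no $z_j$ is far from $I_j$. We have $|\phi_I|\lesssim\chi_I$ and $|(z\phi_I)'|\lesssim|I|^{-1}\chi_I$.

The sum $F=\sum_R\nu(R)^t\phi_R$ is finite. Applying (15) in each variable gives $\|F\|_{B_p}\lesssim\mathcal E(\nu)^{1/p}$. Taking the real part of $\int F\,d\nu$, we obtain
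$$\mathcal E(\nu)\lesssim\|\nu\|_*\,\mathcal E(\nu)^{1/p}+\sum_{j=1}^n\sum_R\nu(R)^t\int_{z_j\text{ far from }I_j}\chi_R\,d\nu. \tag{19}$$

Consider the term $j=1$; the others are identical. For a box $R'$ in the remaining variables, let $\nu_{R'}$ be the $z_1$-marginal of $\chi_{R'}\nu$. Let $\nu'$ be the marginal of $\nu$ in the remaining variables. We have $\nu(S(I)\times R')\lesssim\nu_{R'}(S(I))$. By (17) and Hölder's inequality, the term is at most a constant times
$$\sum_{R'}|\nu_{R'}|^t\mathcal E(\nu_{R'})^{1/s}\le\Big(\sum_{R'}|\nu_{R'}|^s\Big)^{1/p}\Big(\sum_{R'}\mathcal E(\nu_{R'})\Big)^{1/s}.$$
By (16) and (14), this is $\lesssim\mathcal E(\nu')^{1/p}\mathcal E(\nu)^{1/s}$.

The induction hypothesis, and testing on functions independent of $z_1$, give $\mathcal E(\nu')\lesssim\|\nu'\|_*^s\lesssim\|\nu\|_*^s$. So (19) becomes
$$\mathcal E(\nu)\lesssim\|\nu\|_*\,\mathcal E(\nu)^{1/p}+\|\nu\|_*^{s/p}\mathcal E(\nu)^{1/s}.$$
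Since $\mathcal E(\nu)<\infty$, this proves (18).

To finish, we may assume by monotone convergence that $\mu$ has compact support. Let $\|f\|\le1$. In the real space $L^2(\mu)$ consider the convex set
$$\mathcal C=\{u:\ u\le\operatorname{Re}F\ \ \mu\text{-a.e. for some }F\text{ with }\|F\|_{B_p}\le C_2\}.$$
Suppose that $Tf$ is not in its closure. Then some $h\in L^2(\mu)$ satisfies $\int Tf\,h\,d\mu>\sup_{u\in\mathcal C}\int uh\,d\mu$, and necessarily $h\ge0$. For $\nu=h\mu$ this gives
$$C_2\|\nu\|_*<\int Tf\,d\nu\le\mathcal E(\nu)^{1/s},$$
contradicting (18).

Thus $Tf$ is an almost everywhere limit of elements of $\mathcal C$. By Fatou's lemma applied to their positive parts, $\|Tf\|_{L^q(\mu)}$ is at most $C_2$ times the embedding norm. ∎
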